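\documentclass[12pt]{amsart}
\usepackage{amssymb}

\DeclareFontEncoding{OT2}{}{}
\newcommand{\textcyr}[1]{{\fontencoding{OT2}\fontfamily{wncyr}\fontseries{m}\fontshape{n}\selectfont #1}}
\newcommand{\Sha}{{\mbox{\textcyr{Sh}}}}

\newcommand{\Q}{{\mathbf Q}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\F}{{\mathbf F}}
\newcommand{\Fbar}{{\overline{\F}}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\Aff}{{\mathbf A}}
\newcommand{\bb}{{\mathbf b}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\UU}{{\mathcal U}}
\newcommand{\ZZ}{{\mathcal Z}}
\newcommand{\Sym}{{\mathfrak S}}
\newcommand{\PIC}{{\operatorname{\bf Pic}}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\rad}{\operatorname{rad}}
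\newcommand{\disc}{\operatorname{disc}}
\newcommand{\ur}{{\operatorname{ur}}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{rems}{Remarks}

\begin{document}

\title[Zero-cycles on twists of a double cover]
{Zero-cycles of degree one on almost all twists of a double cover}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14G12; Secondary 11G30, 11G35, 11R45, 14C25}
\keywords{Shafarevich-Tate group, Hasse principle, zero-cycle, Selmer group,
quadratic twist, K3 surface, variety of general type}

\maketitle

\section{Introduction}

We show in this paper that if Shafarevich-Tate groups are finite,
then almost all quadratic twists of a double cover of projective space
satisfy the Hasse principle for zero-cycles of degree~1.
The branch locus must be geometrically irreducible,
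and nothing else is assumed about it.
In particular the varieties may be of general type, and general in moduli.

Fix a form $f \in \Z[x_0,\dots,x_n]$ of even degree $d$
which is irreducible over $\Qbar$ (so $n \ge 2$).
For $a \ne 0$, let $X_a$ be a smooth projective model of the double cover
	$$a y^2 = f(x_0,\dots,x_n)$$
of $\PP^n$.

\begin{theorem}
\label{main}
Assume that $\Sha(J)[2^\infty]$ is finite
for the jacobians $J$ of hyperelliptic curves over $\Q$.
Then the number of squarefree integers $a$ with $|a| \le A$
such that $X_a$ has a zero-cycle of degree~1 over every completion of $\Q$,
but not over $\Q$, is
	$$O_f\left( \frac{A}{(\log\log A)^{1/4}} \right).$$
\end{theorem}

\begin{rems}
\mbox{}
\begin{enumerate}
\item The variety $X_a$ has a zero-cycle of degree~1 over a field
	if and only if $f$ takes a value in $aE^{\ast 2}$
	over some extension $E$ of odd degree.
	Over $\Q_v$ this is automatic for $v$ outside a finite set
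	depending only on $f$ (Section~\ref{curves}),
	so the local conditions hold for a positive proportion of~$a$.
	The number fields $E$ that we obtain
	have degree bounded in terms of $f$.
\item If $f$ is nonsingular, then $X_a$ is geometrically simply connected.
	It has trivial canonical class if $d=2n+2$,
	and is of general type if $d>2n+2$.
	The case $n=2$, $d=6$ covers the twists of every K3 double plane,
	whatever its Picard number.
\item The theorem falls short of the conjecture recalled below.
	It does not decide the question for any prescribed value of $a$,
	and it says nothing about weak approximation.
\end{enumerate}
\end{rems}

Colliot-Th\'el\`ene~\cite{ct}, following \cite{cts} and \cite{katosaito},
conjectured that the Brauer-Manin obstruction accounts for
every failure of the Hasse principle for zero-cycles of degree~1,
on every smooth projective variety over a number field.
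For curves this follows from the finiteness of $\Sha$~\cite{saito}.
The fibration method~\cite{hw} gives many cases
that are fibered in rationally connected varieties.
Results for almost all members of a family,
such as \cite{bls} and \cite{freisofos},
also concern rationally connected varieties.
For simply connected varieties that are not uniruled,
the main tool has been Swinnerton-Dyer's method,
which also assumes the finiteness of $\Sha$.
It applies to certain pencils of genus~1 curves
(under Schinzel's hypothesis)~\cite{ctssd}
and to Kummer varieties \cite{ssd}, \cite{hs}, \cite{morgan}, \cite{bartelmorgan}.
The closest precedent for Theorem~\ref{main} is a recent theorem of
Colliot-Th\'el\`ene, Scavia and Skorobogatov~\cite{ctss}
on surfaces of general type $y^2=f_1(x_1)f_2(x_2)$.
It treats individual surfaces, over any number field,
under hypotheses on the Galois groups and reductions of $f_1$ and $f_2$.
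Its proof depends on the fact that these surfaces
are dominated by products of curves.
No such structure is available for a general $f$.

If $X_a$ has no zero-cycle of degree~1,
then for every curve $C \rightarrow X_a$
having divisors of degree~1 everywhere locally,
$\PIC^1_C$ is a nonzero element of the Shafarevich-Tate group of the jacobian.
Algebraic families consisting entirely of nonzero elements do exist.
Colliot-Th\'el\`ene and Poonen~\cite{ctp} built one
from a pencil of genus~2 curves on a K3 double plane,
detecting the non-triviality with the Cassels-Tate pairing.
We deduce Theorem~\ref{main} from the following unconditional result,
which shows that for almost all $a$
the pairing cannot obstruct all the curves on $X_a$ (see Lemma~\ref{parity}).

\begin{theorem}
\label{selmer}
There exists $g \ge 2$, depending only on $f$, with the following property.
Consider the squarefree $a$ with $|a| \le A$
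such that $X_a$ has a zero-cycle of degree~1 over every $\Q_v$.
For all but $O_f(A/(\log\log A)^{1/4})$ of them,
there exist a hyperelliptic curve $C$ of genus $g$ over $\Q$
and a morphism $C \rightarrow X_a$ such that
\begin{itemize}
\item[(1)] $C$ has a divisor of degree~1 over every $\Q_v$.
\item[(2)] The 2-Selmer group of the jacobian of $C$ has order~2.
\end{itemize}
\end{theorem}

The curve $C$ will be the inverse image of a rational curve
of large degree in $\PP^n$, say $ay^2=F(x)$ with $\deg F=N$.
In Swinnerton-Dyer's method the curve is given
and one chooses the twisting primes.
Here the primes are given, and we choose the curve.
We start with about $(\log A)^4$ candidates for $F$,
and go through the primes dividing $a$ in increasing order,
retaining at each prime the candidates
whose Selmer group changes in the way we want.
(Following a Selmer group one prime at a time is an idea from
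\cite{sd}, \cite{kmr} and \cite{kp}.)
The Selmer groups involve class groups,
for which we have only the trivial bound.
This suffices because the resulting bound on the dimension
is $400d^2\log\log A$ however large $N$ is,
while each of the roughly $\log\log A$ primes dividing $a$
can remove about $\log N$ classes.
The theorem of Lemke Oliver and Smith~\cite{los}
on the Chebotarev theorem for almost all fields
lets us show that enough candidates survive.

The letter $v$ denotes a place of $\Q$, and $p$, $q$, $\ell$ denote primes.
We write $\omega(m)$ for the number of primes dividing $m$,
and $\Sym_N$ for the symmetric group.
If $M$ is a number field,
$\rad(M)$ is the product of the primes that ramify in it.
{}From Section~\ref{family} on,
implied constants depend only on $f$
and on choices made once and for all in terms of $f$.

\section{Twists of a hyperelliptic curve}
\label{onecurve}

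The results of this section are standard.
We collect them in the form needed later,
and deduce Theorem~\ref{main} from Theorem~\ref{selmer}.

\subsection{The 2-torsion of the jacobian}

Let $F \in \Z[x]$ have degree $N=2g+2 \ge 6$,
discriminant $\Delta$, and Galois group $\Sym_N$.
For $b$ in $\Q^\ast$ or $\Q_v^\ast$,
let $C_b$ be the smooth projective curve $by^2=F(x)$,
and let $J_b$ be its jacobian.
Let $P$ be the $\F_2$-vector space of subsets of the set of roots of $F$,
and let $P_0$ be the subspace of subsets of even size.
Then $J_b[2]$ is the quotient $V$ of $P_0$
obtained by identifying each subset with its complement.
Neither $V$ nor its Weil pairing depends on $b$.
The subsets of odd size, modulo complements, form a torsor of $V$.
Its class $w \in \HH^1(\Q,V)$ maps to the class of $\PIC^1_{C_b}$
in the cohomology of $J_b$.
The $\Sym_N$-module $V$ is faithful and simple, with endomorphism ring $\F_2$,
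and $\HH^1(\Sym_N,V)$ has order~2 and is generated by $w$.
For these facts see \cite[\S8]{morgan} or \cite[\S3]{ctss}.

\begin{lemma}
\label{cycles}
If $\sigma \in \Sym_N$ has $c$ cycles, at least one of which has odd length,
then $\dim V/(\sigma-1)V = c-2$.
\end{lemma}

\begin{proof}
This dimension equals $\dim V^\sigma$.
Because of the odd cycle, $\sigma$ maps no subset to its complement.
Hence $V^\sigma$ consists of the unions of cycles having even size,
modulo complements.
\end{proof}

For $j \ge 0$ let $\Gamma_j = V^j \rtimes \Sym_N$.
Call an element of $\Gamma_j$ {\em odd} if its image in $\Sym_N$ is odd.

\begin{lemma}
\label{fields}
\mbox{}
\begin{enumerate}
\item A normal subgroup of $\Gamma_j$ containing an odd element is $\Gamma_j$.
\item If $s_1,\dots,s_j \in \HH^1(\Q,V)$ are linearly independent modulo $w$,
	then cocycles representing them define a surjection
	$\Gal(\Qbar/\Q) \rightarrow \Gamma_j$.
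\item If $q \nmid 2\Delta$ and the $s_i$ are unramified at $q$,
	then so is this surjection.
	If it maps $\Frob_q$ to $(e_1,\dots,e_j;\sigma)$,
	then the localization of $s_i$ in $\HH^1_\ur(\Q_q,V)=V/(\sigma-1)V$
	is the class of $e_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
A subgroup $H$ as in (1) surjects onto $\Sym_N$
and acts trivially on $V^j/(H \cap V^j)$.
The only quotient of $V^j$ with trivial action is $0$, so $H=\Gamma_j$.

In (2), the restrictions of the $s_i$ to the splitting field of $F$
are linearly independent equivariant homomorphisms to $V$,
by the inflation-restriction sequence.
The image of their product is a submodule of $V^j$.
Every proper submodule is killed by a nonzero $\F_2$-linear combination
of the projections, so the image is $V^j$.
Part (3) follows from the definitions.
\end{proof}

\subsection{Local conditions}

For $b \in \Q_v^\ast$ let $L_v(b) \subset \HH^1(\Q_v,V)$
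be the image of $J_b(\Q_v)$ under the Kummer map.
It depends only on $b$ modulo squares,
and is its own annihilator for the local Tate pairing.
It contains $w$ if $C_b$ has a divisor of degree~1 over $\Q_v$.
For odd $p$ we have $\dim L_p(b) = \dim \HH^0(\Q_p,V) \le N$.
Below, $0$ counts as a square.

\begin{lemma}
\label{local}
Let $p$ be odd, and let $b \in \Q_p^\ast$.
\begin{enumerate}
\item If $b$ is a unit and $v_p(\Delta) \le 1$,
	then $L_p(b)=\HH^1_\ur(\Q_p,V)$.
\item If $v_p(b)=1$ and $p \nmid \Delta$,
	then $L_p(b) \cap \HH^1_\ur(\Q_p,V)=0$.
\item The curve $C_b$ has a divisor of degree~1 over $\Q_p$
	if $b$ is a unit and $F \bmod p$ is not a square in $\Fbar_p[x]$,
	and also if $p \nmid \Delta$ and $\Frob_p$ has a cycle of odd length.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The evident model of $C_b$ over $\Z_p$ is regular,
with geometrically integral fibers \cite[Lemma~3]{ctp}.
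Hence the N\'eron model of $J_b$ has connected fibers \cite[9.6/1]{blr},
and $J_b(\Q_p^\ur)$ is 2-divisible.
Thus $L_p(b) \subset \HH^1_\ur(\Q_p,V)$,
and both groups have the order of $\HH^0(\Q_p,V)$.

(2) Inertia acts on $J_b[2^\infty]$ through a non-trivial character
with values $\pm 1$, so $J_b(\Q_p^\ur)[2^\infty]=V$.
Since $p$ is odd, each element of $L_p(b)$
comes from a torsion point of 2-power order.
If the element is unramified,
then that point lies in $2J_b(\Q_p^\ur)[2^\infty]=0$.

(3) It suffices to find a point of odd degree.
In the first case the reduction of $by^2=F(x)$ is geometrically integral,
so it has smooth points over all large extensions of $\F_p$,
and these lift by Hensel's Lemma.
In the second case there is a Weierstrass point of odd degree.
\end{proof}

\subsection{Selmer groups}

Let $\bb=(b_v)$, where $b_v \in \Q_v^\ast$ is a unit for almost all $v$, and put
	$$\Sel(\bb) = \{ s \in \HH^1(\Q,V) : s_v \in L_v(b_v) \text{ for all } v \}.$$
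When every $b_v$ equals $a \in \Q^\ast$, this is the 2-Selmer group of $J_a$.
Part (2) of the next lemma is the device of Mazur and Rubin~\cite{mazurrubin}.

\begin{lemma}
\label{switch}
Suppose that $\bb$ and $\bb'$ differ only at an odd prime $q$.
\begin{enumerate}
\item We have $\dim \Sel(\bb') \le \dim \Sel(\bb) + N$.
\item Suppose that $q \nmid \Delta$, that $v_q(b_q)=0$ and $v_q(b'_q)=1$,
	and that $\Sel(\bb) \rightarrow \HH^1_\ur(\Q_q,V)$ is surjective.
	Then $\Sel(\bb')$ is the kernel of this map.
\end{enumerate}
\end{lemma}

\begin{proof}
The classes vanishing at $q$ are the same in the two groups, which gives (1).
In (2), let $s \in \Sel(\bb')$.
By reciprocity, $s_q$ is orthogonal to the image of $\Sel(\bb)$,
which is $\HH^1_\ur(\Q_q,V)=L_q(b_q)$.
Hence $s_q$ is unramified, and $s_q=0$ by Lemma~\ref{local}(2).
\end{proof}

\begin{lemma}
\label{trivialbound}
Let $\Sigma$ be a finite set of places containing $\infty$,
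the primes dividing $2\Delta$,
and the primes $p$ for which $b_p$ is not a unit.
Then
	$$\dim \Sel(\bb) \le \log_2|\Delta| + O_N(\#\Sigma).$$
\end{lemma}

\begin{proof}
Let $G$ be the Galois group of the maximal extension of $\Q$
unramified outside $\Sigma$.
Then $\Sel(\bb) \subset \HH^1(G,V)$.
Since $P/P_0$ and the kernel of $P_0 \rightarrow V$ have order~2,
	$$\dim \HH^1(G,V) \le \dim \HH^1(G,P) + 1 + \dim \HH^2(G,\F_2).$$
The last term is at most $\#\Sigma$.
Let $h$ be the class number of $\Q[x]/(F)$.
Shapiro's Lemma and Kummer theory give
$\dim \HH^1(G,P) \le N\#\Sigma + \log_2 h$.
The discriminant of this field divides $\Delta$ \cite{birchmerriman},
so $h \ll_N |\Delta|$.
\end{proof}

\subsection{The Cassels-Tate pairing}

\begin{lemma}
\label{parity}
Let $a \in \Q^\ast$.
Suppose that $C_a$ has a divisor of degree~1 over every $\Q_v$,
and that the 2-Selmer group of $J_a$ has order~2.
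Then $\Sha(J_a)[2^\infty]$ is divisible,
so the class of $\PIC^1_{C_a}$ is in the kernel of the Cassels-Tate pairing.
If $\Sha(J_a)[2^\infty]$ is finite,
then $C_a$ has a closed point of odd degree at most $g+1$.
\end{lemma}

\begin{proof}
The curve has a divisor of degree $g-1$ over every $\Q_v$.
By Theorem~8 and Corollary~12 of~\cite{poonenstoll},
the quotient of $\Sha(J_a)[2^\infty]$ by its maximal divisible subgroup
then has even 2-rank.
That rank is at most~1, so the quotient is trivial.
The class of $\PIC^1_{C_a}$ lies in $\Sha(J_a)[2]$,
whence the first assertion.

Under the finiteness hypothesis this class is zero,
so $\PIC^1_{C_a}$ has a rational point.
The obstruction to representing it by a rational divisor lies in $\Br(\Q)$.
It vanishes in each $\Br(\Q_v)$ because of the local divisors of degree~1,
so it vanishes.
Thus $C_a$ has a divisor of degree~1.
By Riemann-Roch it has effective divisors of degrees $g$ and $g+1$.
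\end{proof}

The proof applies to any hyperelliptic curve $ay^2=F(x)$.
Since $X_a$ always has a zero-cycle of degree~2,
Theorem~\ref{selmer} implies Theorem~\ref{main}.

\section{A family of hyperelliptic curves}
\label{family}

Here we construct the candidates for the curve $C$ of Theorem~\ref{selmer}.

\subsection{Rational curves in projective space}
\label{curves}

By the Lang-Weil estimates,
there is a finite set of places $S_0 \supset \{2,\infty\}$
such that for $p \notin S_0$ the reduction of $f$ is irreducible over $\Fbar_p$
and has a zero in $\F_p^{n+1}$ at which $\nabla f \ne 0$.
For these $p$, the form $f$ takes all values in $p\Z_p$.

Call $b \in \Q_v^\ast$ {\em admissible}
if $X_b$ has a zero-cycle of degree~1 over $\Q_v$.
By the moving lemma, this means that
\begin{equation}
\label{admissible}
	f(\xi) \in bE^{\ast 2}
	\quad \text{for some $E/\Q_v$ of odd degree and some $\xi \in E^{n+1}$.}
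\end{equation}
For $v \notin S_0$ every $b$ is admissible, with $E=\Q_v$.
Each $\Q_v^\ast/\Q_v^{\ast 2}$ is finite,
so the degrees needed in~(\ref{admissible}) are bounded
independently of $v$ and $b$.

Let $B=800d^2$.
Fix $r \ge 1$, and put $e=2r+1$ and $N=de=2g+2$.
We take $r$ so large that
\begin{itemize}
\item[(a)] in~(\ref{admissible}) one can always take $[E:\Q_v] \le e$, and
\item[(b)] at least three quarters of the elements of $\Sym_N$
	have both a cycle of odd length and at least $B+2$ cycles.
\end{itemize}
Condition (b) holds for large $N$,
because the proportion of elements with no odd cycle is $2^{-N}\binom{N}{N/2}$,
and the number of cycles has mean and variance asymptotic to $\log N$.

Let $z=(u_0,u_0',\dots,u_r,u_r')$ with $u_j,u_j' \in \Aff^{n+1}$,
so that $z \in \Aff^\nu$ with $\nu=(n+1)(e+1)$.
Let $\phi_z$ be the unique $(n+1)$-tuple of polynomials of degree at most $e$
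with $\phi_z(j)=u_j$ and $\phi_z'(j)=u_j'$ for $0 \le j \le r$.
Over $\Z[1/r!]$ the map $z \mapsto \phi_z$ is a linear isomorphism.
Let $D$ be a power of $r!$ clearing its denominators, and put
	$$F_z(x) = f(D\phi_z(x)) \in \Z[z][x].$$
We regard $F_z$ as a binary form of degree $N$,
with discriminant $\Delta(z) \in \Z[z]$ of degree $d(2N-2)$.
If $z \in \Z^\nu$ and $\Delta(z) \ne 0$,
then the smooth projective curve $ay^2=F_z(x)$ maps to $X_a$.

\begin{lemma}
\label{geometry}
\mbox{}
\begin{enumerate}
\item Let $p \notin S_0$ be a prime greater than $r$, and let $0 \le j \le r$.
	There exist $u \in \Z^{n+1}$
	and a nonzero $R \in \F_p[z]$ of degree $O(1)$,
	not involving $u_j$ or $u_j'$, with the following property.
	If $z \in \Z^\nu$ satisfies
	$$u_j \equiv u \pmod{p^2}, \qquad u_j' \equiv 0 \pmod p, \qquad R(z) \ne 0,$$
	then $v_p(\Delta(z))=1$, the form $F_z \bmod p$ has a simple root,
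	and inertia at $p$ acts on the roots of $F_z$ by a transposition.
\item The Galois group of $F_z$ over $\Q(z)$ is $\Sym_N$.
\item There are finitely many polynomials in $\Z[z]$,
	with no common factor in $\Q[z]$,
	all of which vanish modulo $p$ at $z \in \Z^\nu$
	whenever $F_z \bmod p$ is a square in $\Fbar_p[x]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose $u$ with $v_p(f(u))=1$ and $\nabla f(u) \not\equiv 0 \pmod p$.
Over $\Fbar_p$, consider the affine space of $z$ with $u_j=u$ and $u_j'=0$.
On it we have $F_z=(x-j)^2 G_z$ with $G_z$ a form of degree $N-2$.
Let $R=G_z(j) \disc(G_z)$.
The factor $G_z(j) = D^d\, \nabla f(u) \cdot \phi_z''(j)/2$
is not identically zero.
Since $e \ge 3$, the 1-jet $(\xi,\xi')$ of $\phi_z$
at a given point of $\PP^1 \setminus \{j\}$
is a surjective affine function of $z$.
Since $f$ is irreducible,
the equations $f(\xi)=\nabla f(\xi) \cdot \xi'=0$
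define a set of codimension at least~2.
Hence for general $z$ the only multiple root of $F_z$ is $j$, and $R \ne 0$.

For $z \in \Z^\nu$ as in the statement,
Hensel's Lemma gives $F_z=QG$ over $\Z_p$,
where $Q$ is monic, $Q \equiv (x-j)^2 \pmod p$,
and both $\disc(G)$ and the resultant of $Q$ and $G$ are units.
As $v_p(F_z(j))=1$, the polynomial $Q(x+j)$ is Eisenstein.
The assertions follow.

(2) By (1), $\Delta(z)$ is not the zero polynomial,
and the Galois group contains a transposition,
since that of a specialization does.
By Lagrange interpolation, the variety of $(z,x_1,x_2)$
with $x_1 \ne x_2$ and $F_z(x_1)=F_z(x_2)=0$
is the product of an open subset of $\Aff^2$,
two copies of the cone $f=0$, and an affine space.
It is irreducible, so the Galois group is 2-transitive.
Therefore it is $\Sym_N$.

(3) The squaring map on binary forms of degree $N/2$
is a finite morphism over $\Z$, so its image is closed.
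Pull back equations for the image by $z \mapsto F_z$.
They define a cone in $\Aff^\nu_{\Qbar}$.
Choose $\xi,\xi'$ with $f(\xi)=0$ and $\nabla f(\xi) \cdot \xi' \ne 0$.
For $j=0,1$, let $z_j$ have $(u_j,u_j')=(\xi,\xi')$
and all other coordinates zero.
If $z$ is a nonzero linear combination of $z_0$ and $z_1$,
then $F_z$ has a simple root at $0$ or at $1$.
So the cone meets a plane only at the origin,
and has codimension at least~2.
\end{proof}

\subsection{Local points on the curves}
\label{localpoints}

By Lemma~\ref{geometry}(2) and the theorems of Hilbert and Chebotarev,
we can find $z^0 \in \Z^\nu$
and distinct primes $\ell_1,\ell_2 \notin S_0$ not dividing $\Delta(z^0)$,
whose Frobenius elements act on the roots of $F_{z^0}$
with cycle types $(1,N-1)$ and $(3,N-3)$.
Let $S$ consist of $S_0$, $\ell_1$, $\ell_2$,
the primes up to $2 \deg \Delta$ (which include those dividing $D$),
and the primes modulo which $\Delta$ is the zero polynomial.

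For each $v \in S$ and each admissible class $b \in \Q_v^\ast/\Q_v^{\ast 2}$,
we choose a nonempty open set $U_v(b)$ of parameters $z$
such that $by^2=F_z(x)$ has a point of odd degree over $\Q_v$.
For $v=\ell_1,\ell_2$ we take the residue class of $z^0$,
which works by Lemma~\ref{local}(3).
Otherwise take $E=\Q_v(\alpha)$ and $\xi$ as in~(\ref{admissible}),
with $[E:\Q_v] \le e$.
Some $z \in \Q_v^\nu$ has $\phi_z(\alpha)=\xi$.
Since $d$ is even, the set of $z$ with $F_z(\alpha) \in bE^{\ast 2}$
is therefore nonempty, open, and stable under scaling by $\Q_v^\ast$.
We let $U_v(b)$ be a residue class of $\Z_v^\nu$ contained in it
if $v$ is finite, and a bounded open box contained in it if $v=\infty$.

\subsection{Sieving the parameters}

\begin{prop}
\label{candidates}
There exists $\delta \in (0,1)$ such that the following holds for large $T$.
Let $b_v \in \Q_v^\ast$ be admissible for each $v \in S$,
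and let $m_0 \le T^\delta$ be a squarefree positive integer
with no prime factor in $S$.
Then there is a set $\ZZ \subset \Z^\nu$ with $\#\ZZ \ge T^{r/2}$
such that each $z \in \ZZ$ has the following properties.
\begin{enumerate}
\item $F_z$ has Galois group $\Sym_N$, and $0<|\Delta(z)| \le T^{30d^2r}$.
\item For $v \in S$, the curve $b_vy^2=F_z(x)$
	has a divisor of degree~1 over $\Q_v$.
	For $q \mid m_0$, the polynomial $F_z$ has a root in $\Q_q$.
	For every other prime $p$, $F_z \bmod p$ is not a square in $\Fbar_p[x]$.
\item There is a set $\Lambda(z)$ of $r$ primes $p>T$ with $v_p(\Delta(z))=1$,
	at each of which inertia acts by a transposition.
	The map $z \mapsto \Lambda(z)$ is injective.
\item Each prime factor of $\Delta(z)$
	lies in $S$, divides $m_0$, or exceeds $T^\delta$.
\end{enumerate}
\end{prop}

\begin{proof}
There are at least $T^{r/2}$ sets $\{p_1,\dots,p_r\}$ of $r$ primes in $(T,2T]$.
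We find one $z$ for each of them.
Let $\A$ be the set of $z \in \Z^\nu \cap T^5 U_\infty(b_\infty)$
satisfying these congruences:
\begin{itemize}
\item $z \in U_v(b_v)$ for each finite $v \in S$;
\item for $q \mid m_0$, the pair $(u_0,u_0')$ is congruent modulo $q$
	to a chosen pair $(\xi,\xi')$ over $\F_q$
	with $f(\xi)=0$ and $\nabla f(\xi) \cdot \xi' \ne 0$;
\item for $1 \le j \le r$, the pair $(u_j,u_j')$
	satisfies the two congruences of Lemma~\ref{geometry}(1) for $p=p_j$.
\end{itemize}
Then $\A$ is a product of $\nu$ arithmetic progressions,
each with at least $T^2$ terms.
Every $z \in \A$ satisfies the first two assertions of (2),
and $|\Delta(z)| \le T^{10dN} \le T^{30d^2r}$.

The coordinates other than $u_j,u_j'$
run through progressions with difference prime to $p_j$.
So the polynomial $R$ of Lemma~\ref{geometry}(1)
vanishes for a proportion $O(1/T)$ of $\A$.
We discard these $z$, for each $j$.
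The remaining ones satisfy (3) with $\Lambda(z)=\{p_1,\dots,p_r\}$.
They also satisfy (1):
the cycle types at $\ell_1$ and $\ell_2$ make the Galois group 2-transitive,
and it contains a transposition.

Next we sieve by the primes $p \le T^\delta$
with $p \notin S$ and $p \nmid m_0$.
The proportion $\rho(p)$ of zeros of $\Delta$ in $\F_p^\nu$
is at most $(\deg \Delta)/p \le 1/2$.
If $m$ is a product of distinct sieving primes,
the proportion of $z \in \A$ with $m \mid \Delta(z)$
is $\prod_{p \mid m} \rho(p) + O(m/T^2)$.
Apply the fundamental lemma of sieve theory \cite[Lemma~6.3]{ik}
with level $T^{1/2}$.
If $\delta$ is small enough in terms of $\deg\Delta$,
it shows that (4) holds for a proportion at least
	$$\tfrac12 \prod_p (1-\rho(p)) - O(1/T) \ge (\log T)^{-O(1)}.$$

For the last assertion of (2),
only the primes $p>T^\delta$ other than the $p_j$ remain to be considered.
They divide none of the differences of our progressions.
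We claim that for any fixed finite set of integer polynomials
with no common factor over $\Q$,
the proportion of $z$ for which one such $p$ divides all their values
is $O(T^{-\delta})$.
Together with Lemma~\ref{geometry}(3), this will finish the proof.

The claim is a form of Ekedahl's sieve \cite{ekedahl},
and we prove it as in \cite{poonensquarefree},
by induction on the number of variables.
With no variables it is trivial.
Write $z=(z',z'')$, where $z''$ is the last variable.
By Gauss's Lemma,
the ideal generated by the polynomials contains a nonzero $R_0 \in \Z[z']$.
It vanishes for a proportion $O(T^{-2})$ of the $z'$.
For any other $z'$, the integer $R_0(z')$
has $O(1)$ prime factors $p>T^\delta$.
If one of our polynomials, specialized at $z'$, is nonzero in $\F_p[z'']$,
then $p$ divides its value for a proportion $O(1/p+T^{-2})$ of the $z''$.
If not, then $p$ divides the values at $z'$
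of all the coefficients of the powers of $z''$.
These coefficients have no common factor, so induction applies.
\end{proof}

\section{Frobenius elements in the family}
\label{frobenius}

We must show that a typical prime $q$
has the Frobenius element we want for a fair share of the candidates.

\subsection{Review of the Chebotarev theorem for almost all fields}

\begin{theorem}[Lemke Oliver and Smith]
\label{los}
Given $D_0 \ge 2$ and $\eta>0$, there exist $c_1,c_2>0$
and a set of Galois extensions of $\Q$ of degree at most $D_0$,
called {\em exceptional}, with the following properties.
\begin{enumerate}
\item The number of exceptional $M$ with $\rad(M) \le H$ is $O(H^\eta)$.
\item Let $M \ne \Q$ be Galois of degree at most $D_0$ and not exceptional,
	and let $\chi$ be a faithful irreducible character of $\Gal(M/\Q)$.
	Then for $H \ge (\log 3\rad(M))^{c_1}$,
	$$\Bigl| \sum_{q \le H,\ q \nmid \rad(M)} \chi(\Frob_q) \Bigr|
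		\le H \exp\bigl(-c_2\sqrt{\log H}\bigr).$$
\end{enumerate}
\end{theorem}

This is Theorem~1.9 of~\cite{los}, which is unconditional.
The exceptional fields are the $\epsilon$-bad fields
of Definition~1.8 there, for $\epsilon$ small in terms of $\eta/D_0$.
The statement in~\cite{los} uses the discriminant of $M$,
which lies between $\rad(M)$ and $O_{D_0}(\rad(M)^{D_0})$ in absolute value.

\subsection{Choice of parameters}
\label{parameters}

Define the constants
	$$\tau=\lceil 30d^2r/\delta \rceil, \qquad K=N(\tau+2), \qquad
	\theta=\frac{1}{2^{\tau+1}N!}, \qquad \gamma=\frac{1}{3\tau}.$$
Let $k$ be an even integer with $\gamma k \ge 12(2r+1)$.
We use Theorem~\ref{los} with
	$$D_0=(2^{N^2+\tau}N!)^k, \qquad \eta=\frac{1}{240d^2(2k+2)}.$$
{}From now on $A$ is large in terms of all these.
Put
	$$\lambda=\log\log A, \qquad T=(\log A)^{8/r}, \qquad
	Z=T^{30d^2r}=(\log A)^{240d^2},$$
and let $Y_0$ be the least power of~2 exceeding $\exp(\lambda^{1/4})$.
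Thus $Y_0$ exceeds the primes in $S$, and $Y_0<T^\delta$.
A set $\ZZ$ given by Proposition~\ref{candidates}
has at least $(\log A)^4$ elements.
For each of them $|\Delta(z)| \le Z$,
and $\Delta(z)$ has at most $\tau$ prime factors exceeding $T^\delta$.

Call a nonzero integer $m$ {\em clean}
if $\gcd(m,\rad(M)) \le \rad(M)^{1/2}$
for every exceptional $M$ with $\rad(M)>Z^{2k+2}$.
Divisors of clean integers are clean.

\subsection{Tests}

For $z \in \ZZ$ we use the notation of Section~\ref{onecurve} with $F=F_z$,
writing $V_z$ and $w_z$ for $V$ and $w$.
Let $m$ be a nonzero integer.
A {\em test of level $m$} consists of a set $\UU \subset \ZZ$
with $\#\UU \ge (\log A)^\gamma$, a {\em threshold} $\theta' \ge \theta$,
and the following data for each $z \in \UU$:
\begin{itemize}
\item[(i)] classes $s_1,\dots,s_j \in \HH^1(\Q,V_z)$, with $0 \le j \le N$,
	which are linearly independent modulo $w_z$
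	and unramified outside $S$ and the primes dividing $m\Delta(z)$;
\item[(ii)] a set $\Pi(z)$ of primes $p>T^\delta$ with $p^2 \mid \Delta(z)$;
\item[(iii)] a subset $\C(z) \subset \Gamma_j$, stable under conjugation,
	such that
	$$\theta_z := 2^{-\#\Pi(z)}\, \#\C(z)/\#\Gamma_j \ge \theta'.$$
\end{itemize}
We require that the sets $\Pi(z)$ be pairwise disjoint,
and that no prime of $\Lambda(z) \cup \Pi(z)$ divide $m$.

We say that $z$ {\em passes} at a prime $q \notin S$ if $q \nmid m\Delta(z)$,
the image of $\Frob_q$ in $\Gamma_j$ lies in $\C(z)$,
and $q$ is a square modulo each $p \in \Pi(z)$.
The test {\em fails} at $q$
if fewer than $\theta'\#\UU/2$ elements of $\UU$ pass.

\begin{prop}
\label{test}
Let $Y_0 \le Y \le A$,
and let $m$ be clean, with $\log|m| \le (\log Y)^3$.
Then any test of level $m$ fails at only $O(Y/(\log Y)^{10})$
primes $q \in (Y,2Y]$.
\end{prop}

\begin{proof}
For $z \in \UU$, let $E_z$ be the compositum
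of the $\Gamma_j$-extension of Lemma~\ref{fields}
and the quadratic fields of conductor $p$, for $p \in \Pi(z)$.
It is unramified outside $S$ and the primes dividing $m\Delta(z)$.
In $\Gamma_j \times \{\pm1\}^{\Pi(z)}$,
inertia at any $p \in \Lambda(z)$ lies in the first factor
and contains an odd element.
By Lemma~\ref{fields}(1) its conjugates generate that factor.
Hence $\Gal(E_z/\Q)$ is the whole product.
Moreover,
\begin{equation}
\label{ramified}
\parbox{0.8\textwidth}{every non-trivial irreducible character of $\Gal(E_z/\Q)$
is ramified either at all primes of $\Lambda(z)$ or at some prime of $\Pi(z)$,}
\end{equation}
according as it is non-trivial or trivial on $\Gamma_j$.

Let $h_z(q)$ be $1-\theta_z$ if $z$ passes at $q$, and $-\theta_z$ otherwise.
If the test fails at $q$, then $\sum_z h_z(q) \le -\theta\#\UU/2$.
Since $k$ is even, the number of failures is
\begin{equation}
\label{moment}
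	\ll \frac{1}{(\#\UU)^k} \sum_{(z_1,\dots,z_k) \in \UU^k}
	\Bigl| \sum_{Y<q\le 2Y} h_{z_1}(q) \cdots h_{z_k}(q) \Bigr|.
\end{equation}

Fix a tuple, and ignore the primes dividing $m\prod_i \Delta(z_i)$.
There are $O((\log Y)^4)$ of these, because $\log Z \ll \lambda \le (\log Y)^4$.
At the other primes $h_{z_i}$ is given by a class function of mean zero
on $\Gal(E_{z_i}/\Q)$.
So the inner sum is a combination, with $O(1)$ terms and bounded coefficients,
of sums $\sum_q \psi(\Frob_q)$.
Here $\psi$ is an irreducible constituent of a product $\chi_1 \cdots \chi_k$,
viewed as a character of $\Gal(E_{z_1} \cdots E_{z_k}/\Q)$,
and $\chi_i$ is a non-trivial irreducible character of $\Gal(E_{z_i}/\Q)$.
Let $M$ be the fixed field of the kernel of $\psi$.
Then $[M:\Q] \le D_0$, and
\begin{equation}
\label{radical}
	\rad(M) \le Z^{k+1} \gcd(m,\rad(M)).
\end{equation}
In particular $\log \rad(M) \ll (\log Y)^4$.
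Call the tuple {\em degenerate}
if some such $M$ is either $\Q$ or exceptional.
For any other tuple,
Theorem~\ref{los}(2) shows that the inner sum is $O(Y/(\log Y)^{10})$.
Since $Y \le A$, it remains to show that
the proportion of degenerate tuples is $O((\log A)^{-10})$.

If $M$ is exceptional, then $\rad(M) \le Z^{2k+2}$,
by~(\ref{radical}) and the cleanness of $m$.
By the choice of $\eta$,
only $O(\log A)$ fields $M$ can make a tuple degenerate.
Fix one of them, and let $(z_1,\dots,z_k)$ be a tuple from which it arises.

Suppose that $\chi_i$ is ramified at $p \in \Lambda(z_i) \cup \Pi(z_i)$,
and that $p$ divides no $\Delta(z_{i'})$ with $i' \ne i$.
The normal subgroup generated by inertia at $p$
acts trivially in the representations $\chi_{i'}$ for $i' \ne i$.
It has no nonzero invariants in $\chi_i$, by irreducibility.
So it has none in $\psi$, and $p$ divides $\rad(M)$.
By~(\ref{ramified}), for each $i$ there is therefore
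a set $I_i$ of at most $r$ indices different from $i$
such that
	$$\rad(M) \prod_{i' \in I_i} \Delta(z_{i'})$$
is divisible either by all primes of $\Lambda(z_i)$
or by some prime of $\Pi(z_i)$.

There are $O(1)$ possibilities for $(I_1,\dots,I_k)$; fix one.
Join each $i$ to the elements of $I_i$.
Every subgraph of the resulting graph has a vertex of degree at most $2r$,
so the graph can be colored with $2r+1$ colors.
Hence there is a set $I$ of at least $k/(2r+1)$ indices
with $I_i \cap I = \emptyset$ for all $i \in I$.
Once the $z_{i'}$ with $i' \notin I$ are chosen,
the integer $\rad(M) \prod_{i' \notin I} \Delta(z_{i'})$
has $O(1)$ prime factors exceeding $T^\delta$.
An element $z$ of $\UU$ is determined by $\Lambda(z)$,
and also by any one prime of $\Pi(z)$.
So there are $O(1)$ choices for each $z_i$ with $i \in I$.
Summing over $M$, we find that the proportion of degenerate tuples is
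	$$\ll (\log A)\, (\#\UU)^{-k/(2r+1)} \le (\log A)^{-11}. \qedhere$$
\end{proof}

\section{Selection of the curve}
\label{selection}

We can now give the proof of Theorem~\ref{selmer}.

\subsection{Typical integers}

Call a squarefree $a$ with $|a| \le A$ {\em typical} if
\begin{itemize}
\item[(a)] $a$ is clean,
\item[(b)] $3\lambda/4 \le \omega(a) \le 2\lambda$, and
\item[(c)] for every power of two $Y \ge Y_0$,
	the product $m$ of the primes $p \le 2Y$ dividing $a$
	satisfies $\log m \le (\log Y)^3$ and $2^{\omega(m)} \le (\log Y)^3$.
\end{itemize}

\begin{lemma}
\label{typical}
All but $O(A\lambda^{-1/4})$ of the squarefree $a$ with $|a| \le A$ are typical.
\end{lemma}

\begin{proof}
The integer $\rad(M)$ has $O(\rad(M)^{1/8})$ divisors,
so a given exceptional $M$ prevents $O(A \rad(M)^{-3/8})$ values of $a$
from being clean.
Since $\eta \le 1/4$, Theorem~\ref{los}(1) shows that
(a) fails for $O(AZ^{-1/8})$ values.
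Condition (b) fails for $O(A/\lambda)$ values, by Tur\'an's inequality.
For fixed $Y$, the averages of $\log m$ and $2^{\omega(m)}$
over $0<|a| \le A$ are at most
$\sum_{p \le 2Y} (\log p)/p$ and $\prod_{p \le 2Y}(1+1/p)$.
Both are $O(\log Y)$.
So (c) fails at $Y$ for $O(A/(\log Y)^2)$ values,
and the sum over $Y$ is $O(A/\log Y_0)$.
\end{proof}

Let $a$ be typical, and admissible at every place.
Write $a=a_0q_1 \cdots q_t$,
where the prime factors of $a_0$ are at most $Y_0$,
and $Y_0<q_1<\dots<q_t$.
Put $a_i=a_0q_1 \cdots q_i$.
By (c), $|a_0| \le T^\delta$ and $\omega(a_0)=O(\log\lambda)$.
By (b),
	$$\lambda/2+K \le t \le 2\lambda.$$
Let $\UU_0=\ZZ$ be the set given by Proposition~\ref{candidates},
where $b_v$ is the class of $a$ modulo squares
and $m_0$ is the product of the primes outside $S$ dividing $a_0$.

We will define $\UU_0 \supset \UU_1 \supset \dots \supset \UU_t$.
At step $i$ we set up a test of level $a_{i-1}$ on $\UU_{i-1}$,
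and let $\UU_i$ be the set of elements that pass at $q_i$.
If the test fails, we give up on $a$.
To each $z \in \UU_i$ we will attach a collection $\bb=(b_v)$,
and we write $\Sel_i(z)$ for the group $\Sel(\bb)$ formed with $F=F_z$.
The following will hold throughout.
\begin{itemize}
\item $b_v=a$ if $v \in S$ or $v \mid a_i$, and $b_v$ is a unit otherwise.
\item Each of $q_1,\dots,q_i$ is prime to $\Delta(z)$,
	and its Frobenius has a cycle of odd length on the roots of $F_z$.
\end{itemize}
These have three consequences.
First, by Proposition~\ref{candidates}(2) and Lemma~\ref{local}(3),
each curve $b_vy^2=F_z(x)$ has a divisor of degree~1 over $\Q_v$,
so $w_z \in \Sel_i(z)$.
Second, the elements of $\Sel_i(z)$ are unramified
outside $S$ and the primes dividing $a_i\Delta(z)$.
Third, no prime factor of $\Delta(z)$ exceeding $T^\delta$ divides $a_i$.
The last two are what a test of level $a_i$ requires.

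\subsection{Bounding the Selmer group}
\label{stageone}

For $i \le t-K$ we take $b_v=1$ at all $v \notin S$ not dividing $a_i$.
The test at step $i \le t-K$ has threshold $1/2$, and all $\Pi(z)$ empty.
The other data for $z \in \UU_{i-1}$ are as follows.

If $\dim\Sel_{i-1}(z)>N$,
choose $s_1,\dots,s_N$ in this group, independent modulo $w_z$.
Let $\C(z)$ be the set of $(e_1,\dots,e_N;\sigma)$
such that $\sigma$ has an odd cycle and at least $B+2$ cycles,
and the $e_j$ span $V_z/(\sigma-1)V_z$.
Since $\dim V_z=N-2$,
the spanning condition holds with probability at least $3/4$ for each $\sigma$.
So $\theta_z \ge 9/16$, by the choice of $N$.
If $z$ passes, then Lemmas \ref{cycles}, \ref{fields}(3) and~\ref{switch}(2) give
	$$\dim\Sel_i(z) \le \dim\Sel_{i-1}(z)-B.$$

If $\dim\Sel_{i-1}(z) \le N$, choose no classes,
and let $\C(z)$ be the set of $\sigma \in \Sym_N$ having an odd cycle.
Then $\theta_z \ge 3/4$,
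and $\dim\Sel_i(z) \le 2N$ by Lemma~\ref{switch}(1).

As long as no test has failed,
	$$\#\UU_i \ge 4^{-2\lambda}(\log A)^4 \ge \log A.$$
By Lemma~\ref{trivialbound} and Proposition~\ref{candidates}(4),
	$$\dim\Sel_0(z) \le \log_2 Z + O(\log\lambda) \le 400d^2\lambda = B\lambda/2.$$
There are at least $\lambda/2$ steps.
The dimension drops by at least $B$ at each step while it exceeds $N$,
and once it is at most $2N$ it stays so.
Hence
\begin{equation}
\label{bounded}
	\dim\Sel_{t-K}(z) \le 2N \qquad \text{for all } z \in \UU_{t-K}.
\end{equation}

\subsection{The last primes}
\label{stagetwo}

Let $\Sigma(z)$ be the set of primes $p>T^\delta$ with $p^2 \mid \Delta(z)$.
At these primes $L_p(1)$ may differ from $L_p(a)$,
and we must now allow for this.

Each $\Sigma(z)$ has at most $\tau$ elements.
As $z$ runs through $\UU_{t-K}$,
either one set occurs at least $(\log A)^{1/2}$ times,
or at least $(\log A)^{1/2}$ distinct sets occur.
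In the second case we use the sunflower lemma of Erd\H{o}s and Rado~\cite{erdosrado}:
among $H$ distinct sets of size at most $\tau$,
there are $\gg_\tau H^{1/\tau}$ whose pairwise intersections all coincide.
In either case we can shrink $\UU_{t-K}$,
keeping $\gg (\log A)^{1/(2\tau)}$ elements, so that
	$$\Sigma(z)=\Sigma_0 \sqcup \Pi(z),$$
with $\Sigma_0$ independent of $z$ and the sets $\Pi(z)$ pairwise disjoint.

For $i \ge t-K$ we now take
$b_p=a/p^{v_p(a)}$ for $p \in \Sigma_0$,
and $b_p=a_{t-K}$ for $p \in \Pi(z)$.
We keep $b_p=1$ at the other $p \notin S$ not dividing $a_i$.
This alters $\Sel_{t-K}(z)$,
but by~(\ref{bounded}) and Lemma~\ref{switch}(1)
its dimension is still at most $2N+N\tau=K$.

The test at step $i>t-K$ has threshold $\theta$ and uses these sets $\Pi(z)$.
If $\Sel_{i-1}(z) \ne \langle w_z \rangle$,
choose one class $s_1$ in it outside $\langle w_z \rangle$.
Let $\C(z)$ be the set of $(e_1;\sigma)$
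with $\sigma$ of cycle type $(1,1,N-2)$ and $e_1 \notin (\sigma-1)V_z$.
If $\Sel_{i-1}(z)=\langle w_z \rangle$, choose no classes,
and let $\C(z)$ be the set of $\sigma$ of cycle type $(1,N-1)$.
In both cases $\theta_z \ge \theta$.
As long as no test has failed,
$\#\UU_i \gg (\theta/2)^K(\log A)^{1/(2\tau)}$,
so $\#\UU_i \ge (\log A)^\gamma$.

If $z$ passes, then by Lemmas \ref{cycles} and~\ref{switch}(2)
the dimension drops by~1 in the first case,
and the group is unchanged in the second.
So if no test fails, there exists $z \in \UU_t$,
and $\Sel_t(z)=\langle w_z \rangle$.

Let $C$ be the curve $ay^2=F_z(x)$.
It maps to $X_a$, and it has a divisor of degree~1 over every $\Q_v$,
by Proposition~\ref{candidates}(2) and Lemma~\ref{local}(3).
We check that $L_v(b_v)=L_v(a)$ for all $v$.
If $v \in S$ or $v \mid a$, then $b_v=a$.
The same holds for $p \in \Sigma_0$,
because a prime factor of $\Delta(z)$ exceeding $T^\delta$ does not divide $a$.
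If $p \in \Pi(z)$, then $a/b_p=q_{t-K+1} \cdots q_t$ is a square in $\Q_p$.
At any other $p$, both $a$ and $b_p$ are units,
and $v_p(\Delta(z)) \le 1$ by Proposition~\ref{candidates}(4),
so Lemma~\ref{local}(1) applies.
Thus $\Sel_t(z)$ is the 2-Selmer group of the jacobian of $C$,
and $C$ is as required in Theorem~\ref{selmer}.

\subsection{Counting the failures}

It remains to bound the number of $a$ for which some test fails.
We make each choice above
(the set $\ZZ$, the classes $s_j$, the sunflower)
by a fixed rule, depending only on the data it is chosen from.

Suppose that the first failure occurs at step $i$.
Let $m=a_{i-1}$, and let $Y$ be the power of two with $Y<q_i \le 2Y$.
Then $Y_0 \le Y \le A$.
The integer $m$ is squarefree, with all prime factors at most $2Y$.
Since $a$ is typical, $m$ is clean,
$\log|m| \le (\log Y)^3$, and $2^{\omega(m)} \le (\log Y)^3$.

The test at step $i$ depends on $a$ only through $m$ and the following data:
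\begin{itemize}
\item the class of $a$ in $\Q_v^\ast/\Q_v^{\ast 2}$,
	for $v \in S$ and for $v \mid m$;
\item the integer $\min(t-i,K)$,
	which records whether Section~\ref{stagetwo} has been reached, and when;
\item if it has been reached,
	the classes of the units $b_p$ modulo squares, for $p \in \Sigma_0$.
\end{itemize}
At an odd prime dividing $m$ there are two possibilities for the class of $a$.
So for given $m$ there are $O(2^{\omega(m)})=O((\log Y)^3)$ possible tests.
By Proposition~\ref{test},
$q_i$ lies in a set of $O(Y/(\log Y)^7)$ primes depending only on $m$ and $Y$.
Since $mq_i$ divides $a$, the number of $a$ giving this value of $Y$ is
	$$\ll \sum_m \frac{Y}{(\log Y)^7} \cdot \frac{A}{|m|Y}
	\ll \frac{A}{(\log Y)^7} \prod_{p \le 2Y} \Bigl(1+\frac1p\Bigr)
	\ll \frac{A}{(\log Y)^6}.$$
The sum over powers of two $Y \ge Y_0$ is $O(A\lambda^{-5/4})$.
Together with Lemma~\ref{typical},
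this proves Theorem~\ref{selmer}, and with it Theorem~\ref{main}.

\end{document}
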